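\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\renewcommand{\theenumi}{\roman{enumi}}
\title[The transition time for random Galois groups]{The transition time for the Galois group\\ of a random walk on $SL_n(\bZ)$}
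\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w_k$ be a product of $k$ random elementary matrices in $SL_n(\bZ)$, and let $\tau$ be the first time at which every row and every column has been used. We show that, with probability tending to one as $n\to\infty$, the characteristic polynomial of $w_k$ is reducible for all $k<\tau$ and is irreducible, with Galois group $A_n$ or $S_n$, for all $k\ge\tau$. This answers a question of Kowalski. A product of random Nielsen automorphisms of a free group becomes fully irreducible at the same step. The proof uses the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}
\maketitle

\section{Introduction}
For $\gamma\in SL_n(\bZ)$ write $\chi_\gamma(T)$ for its characteristic polynomial and $\bQ(\gamma)$ for the field generated by its eigenvalues. Rivin \cite{Ri} and Kowalski \cite{K1,K2} showed that $\Gal(\bQ(\gamma)/\bQ)$ is typically $S_n$ when $\gamma$ is the endpoint of a long random walk. Jouve, Kowalski and Zywina \cite{JKZ} found the typical Galois group in other arithmetic groups. Lubotzky and Rosenzweig \cite{LR} found it in every finitely generated linear group in characteristic zero whose connected Zariski closure has no central torus. In these theorems the group is fixed, and the walk is long enough to equidistribute in congruence quotients.

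Here we let the group grow, and we find the exact step at which the typical behaviour begins in the basic example. Let $E_1,E_2,\dots$ be independent and uniform among the $2n(n-1)$ elementary matrices $I\pm e_{ij}$, $i\neq j$, and put $w_k=E_k\cdots E_1$. Kowalski \cite{K1} noted that his sieve gives irreducibility of $\chi_{w_k}$ when $k$ is large compared with $n^5\log n$. He asked about the \emph{transition time}, the least $k$ for which $\chi_{w_k}$ is irreducible, and compared it with the time of a coupon collector. Better mixing estimates can lower the exponent $5$. A count of words shows, however, that the walk cannot equidistribute even in $SL_n(\bF_2)$ in $o(n^2/\log n)$ steps.

The matrix $I+\sigma e_{ij}$ adds $\sigma$ times the $j$-th coordinate of a vector to the $i$-th. We call $i$ its \emph{receiver}, $j$ its \emph{source} and $\sigma$ its \emph{sign}. Let
$$
\tau=\min\{k:\text{every index occurs as a receiver and as a source among }E_1,\dots,E_k\}.
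$$
For $k<\tau$ a row or a column of $w_k-I$ is zero, so $T-1$ divides $\chi_{w_k}$. The main theorem says that this is the only obstruction. Call $\gamma$ \emph{large} if $\chi_\gamma$ is irreducible over $\bQ$ and $\Gal(\bQ(\gamma)/\bQ)$ contains $A_n$.

\begin{thm}\label{thm:main}
With probability tending to $1$ as $n\to\infty$, the matrix $w_k$ is large for every $k\ge\tau$.
\end{thm}

This answers Kowalski's question, and it also describes the critical window.

\begin{cor}\label{cor:window}
Let $\tau_1$ be the first time at which $\chi_{w_k}$ is irreducible and $\tau_2$ the last time at which it is reducible. Then $\bP(\tau_1=\tau_2+1=\tau)\to1$, and for $x\in\bR$
$$
\bP(\tau_1\le n\log n+xn)\longrightarrow \exp(-2e^{-x}).
$$
For $k=\lfloor n\log n+xn\rfloor$, with probability tending to $1$ we have $\chi_{w_k}=(T-1)^Zg$, where $g$ is irreducible with Galois group containing $A_{n-Z}$. The law of $Z$ tends to the Poisson law of mean $2e^{-x}$.
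\end{cor}

One purpose of \cite{Ri} was to show that a random automorphism of the free group $F_n=\langle x_1,\dots,x_n\rangle$ is \emph{fully irreducible}: no positive power of it preserves the conjugacy class of a non-trivial proper free factor. This property has the same transition time. Let $\Phi_k$ be the composition of $k$ independent uniform Nielsen automorphisms $x_j\mapsto x_jx_i^{\pm1}$, $x_j\mapsto x_i^{\pm1}x_j$, so that $\Phi_k$ acts on $\bZ^n$ by $w_k$.

\begin{cor}\label{cor:free}
With probability tending to $1$, the automorphism $\Phi_k$ is fully irreducible for exactly those $k$ with $k\geq\tau$, and $F_n\rtimes_{\Phi_k}\bZ$ is hyperbolic for all these $k$.
\end{cor}

We do not decide between $A_n$ and $S_n$ at time $\tau$; see \S\ref{sec:remarks}.

The arithmetic frame of the proof is due to Breuillard and Varj\'u \cite{BV}: the number of distinct irreducible factors of a polynomial is its average number of roots modulo $p$. Under the Riemann hypothesis for Dedekind zeta functions, this was applied to matrices with independent entries in \cite{Eb}, to symmetric matrices in \cite{FJSS}, and to tridiagonal matrices in \cite{BGS}. In place of that hypothesis we use the following theorem of Cureton and Thorner, which builds on \cite{OA}. A larger half-plane is given in \cite{Li}.

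\begin{thm}[{\cite[Theorem 1.1]{CT}}]\label{thm:CT}
For every number field $K$, the function $\zeta_K(s)$ has no zero with $\operatorname{Re}s>31/32$.
\end{thm}

These references are recent preprints. We use Theorem \ref{thm:CT} only in Lemma \ref{lem:PIT}, where any absolute constant below $1$ could replace $31/32$.

The difficulty is to count eigenvalues modulo primes of size $n^A$, with $A$ a large constant. The rows of $w_\tau$ are dependent, and some of them have been changed only once. We single out rows which receive many additions during an initial interval in which they are never a source, and we condition on everything except these additions. Three facts then make the count possible.
\begin{enumerate}
\item After time $\tau$ no eigenvector has small support. This follows from a count of periodic sequences of supports.
\item An eigenvector modulo $p$ with large support has well distributed entries along most of the interval. This combines expansion in $SL_2(\bF_p)$ with a superexponential bound for coranks.
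\item No left eigenvector vanishes on all the chosen rows.
\end{enumerate}
Separating sparse, structured and unstructured vectors is a familiar strategy in the study of singularity of random matrices, where hitting time theorems are known for independent entries \cite{AE}.

Section \ref{sec:supports} treats supports, and Section \ref{sec:finite} counts eigenvectors over finite fields. We prove Theorem \ref{thm:main} for $k\le n^{20}$ in Section \ref{sec:poly}, and for longer walks in Section \ref{sec:long}. Section \ref{sec:apps} contains the corollaries. Two appendices supply the corank bound and the third fact above.

\subsection{Notations}
The integer $n$ is always sufficiently large, and $[n]=\{1,\dots,n\}$. \emph{With high probability} means with probability $1-o(1)$ as $n\to\infty$. The letter $c$ denotes positive constants. These, and implied constants, may depend on constants fixed earlier, but not on $n$, $k$ or $p$. The \emph{weight} $|v|$ of a vector is the size of its support. The support of a subspace is the union of the supports of its vectors.

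Elementary matrices are called \emph{letters}. A \emph{random word} is a sequence of independent uniform letters, and its $\rho$-th \emph{slot} consists of the letters $E_t$ with $(\rho-1)n<t\le\rho n$. The \emph{trajectory} of a vector or matrix $v$ is $v(t)=w_tv$. The \emph{dual word} has letters $(E_t^{\top})^{-1}$, so receivers and sources are exchanged. Its trajectories are called \emph{dual trajectories}. The law of a finite random word is invariant under duality, reversal, cyclic rotation and permutations of $[n]$.

\section{Supports of eigenvectors}\label{sec:supports}
In this section we show that from time $\tau$ on, every eigenvector of $w_k$ has large weight along its whole trajectory. Put
$$k_0=\lceil n(\log n-\log\log\log n)\rceil+1.$$

\begin{lem}\label{lem:coupon}
Fix $x\in\bR$ and let $k=\lfloor n\log n+xn\rfloor$. Let $U$ and $U'$ be the sets of indices which are not receivers, respectively not sources, of the first $k$ letters. Then $|U|,|U'|$ converge to independent Poisson variables of mean $e^{-x}$, and $U\cap U'=\emptyset$ with high probability. In particular $\tau\ge k_0$ with high probability.
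\end{lem}
\begin{proof}
For $S,S'\subset[n]$ of bounded size,
$$\bP(S\subset U,\ S'\subset U')=\Big(1-\frac{|S|+|S'|}{n}+O(n^{-2})\Big)^k\sim (e^{-x}/n)^{|S|+|S'|}.$$
Apply the method of factorial moments. For the last assertion let $x\to-\infty$.
\end{proof}

\subsection{Loops}
Put $\delta_0=10^{-4}$. The next definition lists the ways in which a support can change.

\begin{defn}
A \emph{loop} of the word $E_1,\dots,E_k$ is a sequence $U_0,\dots,U_k=U_0$ of non-empty subsets of $[n]$ of size at most $\delta_0n$, such that, if $E_t$ has receiver $i$ and source $j$, then
\begin{enumerate}
\item $U_t=U_{t-1}$ when $j\notin U_{t-1}$;
\item $U_t=U_{t-1}\cup\{i\}$ when $j\in U_{t-1}$ and $i\notin U_{t-1}$;
\item $U_t$ is $U_{t-1}$ or $U_{t-1}\setminus\{i\}$ when $i,j\in U_{t-1}$.
\end{enumerate}
The letter $E_t$ is \emph{active} if $j\in U_{t-1}$, and the loop is \emph{active} if some letter is. The \emph{cost} of the loop is
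$$\cost=\sum_{t=1}^k\big(\one_{E_t\text{ active}}+|U_{t-1}|/n\big).$$
\end{defn}

For $k\ge\tau$ every loop is active. Let $\cL_k$ be the event that $E_1,\dots,E_k$ has a loop, and let $a(k)$ be the expected total cost of its active loops.

\begin{prop}\label{prop:loops}
For $k\ge k_0$ we have $a(k)\le (\log n)^{O(1)}\,n^{-1}e^{-(k-k_0)/(2n)}$.
\end{prop}
\begin{proof}
An active loop has a time $t$ at which $|U_t|$ is minimal and both indices of $E_t$ lie in $U_{t-1}$. Indeed, take a step down to the minimum, or any active letter if the size is constant. By rotation invariance we may assume $t=k$, losing a factor $k$. Fix $U_0$, of size $s$. All the sets then have size at least $s$, and $|U_{k-1}|\le s+1$.

Put $\theta=1/\log n$, $\theta_x=\theta+\sqrt{x/n}$, and $h(x)=\prod_{y=s+1}^x\theta_y$ for $x\geq s$. To a partial sequence $U_0,\dots,U_t$ assign the mass $h(|U_t|)e^{\theta\cost}$, with the cost summed up to time $t$. Suppose $|U_t|=x$. The three cases in the definition have probabilities $1-x/n$, at most $x/n$, and at most $(x/n)^2$. Summing over the continuations, one step therefore multiplies the expected mass by at most
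$$
e^{\theta x/n}\Big(1-\frac xn+e^\theta\Big(\frac xn\theta_{x+1}+\frac{x^2}{n^2}(1+\theta_x^{-1})\Big)\Big)
\le \exp\Big(-\frac xn(1-6\theta_x)\Big).
$$
Here we used $\theta_{x+1}\le2\theta_x$ and $x/n\le\theta_x^2\leq\theta_x$. For $x\le\delta_0n$ we have $6\theta_x\le0.1$, and $x(1-6\theta_x)$ is increasing, so we may replace $x$ by $s$ on the right.

At time $k-1$ we have $h\ge\theta$. The last letter has both indices in $U_{k-1}$ with probability $O(s^2/n^2)$, and it adds at most $2$ to the cost. Since $\cost\le\theta^{-1}e^{\theta\cost}$,
\begin{equation}\label{eq:loops}
a(k)\ll \frac{k\log^2n}{n^2}\sum_{1\le s\le\delta_0n}s^2\binom ns\exp\Big(-\frac{k-1}{n}\,s(1-6\theta_s)\Big).
\end{equation}
For $k=k_0$ the summand is at most $s^2(e\,n^{6\theta_s}s^{-1}\log\log n)^s$. We have $n^{6\theta_s}\le e^7$ for $s\le\sqrt n$, and $n^{6\theta_s}\le n^{0.1}$ always. So the sum is $(\log n)^{O(1)}$. For $k>k_0$ each summand gains a factor $e^{-0.9(k-k_0)/n}$, while $k\le k_0e^{0.4(k-k_0)/n}$.
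\end{proof}

\begin{cor}\label{cor:loops}
With high probability, $\cL_k$ fails for all $k\ge\max(\tau,k_0)$.
\end{cor}
\begin{proof}
Consider the least $k\ge k_0$ for which there is an active loop. If $k>k_0$, then $E_k$ is active in this loop, as otherwise it could be deleted. By rotation invariance, the expected number of loops in which $E_k$ is active is at most $a(k)/k$. Finally, $a(k_0)+\sum_{k>k_0}a(k)/k=o(1)$.
\end{proof}

\subsection{Reduction modulo two}
\begin{prop}\label{prop:support}
There is an absolute constant $\delta\in(0,1/4)$ such that the following holds outside an event of probability $e^{-cn}$. If $k\le n^{20}$ and $\cL_k$ fails, then every eigenvector $v\in\overline\bQ^{\,n}$ of $w_k$ satisfies $|v(t)|\ge\delta n$ for $0\le t\le k$.
\end{prop}
\begin{proof}
The Galois conjugates of $v$ span a $w_k$-invariant subspace defined over $\bQ$. Reduce its integer points modulo $2$. This gives a non-zero invariant subspace $W\le\bF_2^n$, and the support $U_t$ of $w_tW$ lies in the support of $v(t)$. The sets $U_t$ obey the three rules for a loop. As $\cL_k$ fails, some $U_{t'}$ has more than $\delta_0n$ elements. The average weight in $w_{t'}W$ is $|U_{t'}|/2$. Thus, if $|v(t)|<\delta n$ for some $t$, a rotation of the word has a trajectory over $\bF_2$ which starts and ends with weight below $\delta n$ and passes through the weight $q=\lceil\delta_0n/2\rceil$.

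Let $b$ be the number of vectors of weight below $\delta n$. A word permutes $\bF_2^n$, so by symmetry a random word takes a given vector of weight $q$ to one of these $b$ vectors with probability at most $b/\binom nq$. Apply this from the first time the weight equals $q$, and sum over $k$, the rotation and the initial vector. The total is at most $n^{40}b^2/\binom nq$, which is at most $e^{-cn}$ for small $\delta$.
\end{proof}

\section{Eigenvectors over finite fields}\label{sec:finite}
We now bound the expected number of solutions of $w_kV=V\Lambda$, where $V\in\bF_p^{n\times r}$ and $\Lambda$ is a given $r\times r$ matrix.

\subsection{Two operator bounds}
Let $P$ be the transition matrix of the chain $V\mapsto EV$ on $\bF_p^{n\times r}$, with $E$ a uniform letter. It is symmetric. For $u\in\bF_p^n$ put
$$\varphi(u)=\frac1n\sum_{j=1}^n\cos(2\pi u_j/p).$$

\begin{lem}\label{lem:gap}
For $\alpha,\eta\in(0,1)$ there is $c>0$ such that, for all primes $p$, all $r$ and all $\xi\in\bF_p^r$, the set $\Omega=\{V:|V\xi|\ge\alpha n,\ |\varphi(V\xi)|\ge\eta\}$ satisfies $\|\one_\Omega P^n\|\le e^{-cn}$ on $\ell^2(\bF_p^{n\times r})$.
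\end{lem}
\begin{proof}
Let $\Omega^\pm=\{V:|V\xi|\ge\alpha n/2,\ \pm\varphi(V\xi)\ge\eta/2\}$. A path starting in $\Omega$ stays in $\Omega^+$, or stays in $\Omega^-$, for $\lfloor\alpha\eta n/4\rfloor$ steps. So it suffices to show that $\|\one_{\Omega^\pm}P\one_{\Omega^\pm}\|\le1-c$. This matrix is symmetric with non-negative entries. Hence it suffices to show $\langle f,Pf\rangle\le1-c$ for real unit vectors $f$ supported on $\Omega^\pm$.

For $i\ne j$ let $\Pi_{ij}$ be the projection onto the functions invariant under the copy of $SL_2(\bF_p)$ generated by $E_{ij}=I+e_{ij}$ and $E_{ji}$. By Selberg's theorem the groups $SL_2(\bF_p)$ are expanders for these generators \cite[\S4.4]{Lu}. That is, with an absolute constant,
\begin{equation}\label{eq:selberg}
\|f-\Pi_{ij}f\|^2\ll\|f-f\circ E_{ij}\|^2+\|f-f\circ E_{ji}\|^2 .
\end{equation}
Write $u=V\xi$ and $\psi_{ij}(V)=\cos(2\pi u_i/p)\one_{u_j\ne0}$. On an orbit of this copy of $SL_2(\bF_p)$, the pair $(u_i,u_j)$ is either zero or uniform on $\bF_p^2\setminus\{0\}$. So $\psi_{ij}$ has mean zero on each orbit. It follows that $\Pi_{ij}\psi_{ij}\Pi_{ij}=0$, and $|\langle f,\psi_{ij}f\rangle|\le2\|f-\Pi_{ij}f\|$.

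On $\Omega^\pm$ we have $\pm\sum_{i\ne j}\psi_{ij}\ge\alpha\eta n^2/4-n$. Thus the average of $\|f-\Pi_{ij}f\|$ over $i\neq j$ is at least $\alpha\eta/10$. By \eqref{eq:selberg},
$1-\langle f,Pf\rangle=\frac12\bE\|f-f\circ E\|^2\gg(\alpha\eta)^2$.
\end{proof}

To pass from an operator norm to a trace we cannot afford the dimension $p^{rn}$. The next proposition, proved in Appendix \ref{app:rank}, replaces it by an arbitrarily small power of $n^n$.

\begin{prop}\label{prop:HS}
Given $A,\gamma>0$, there are an integer $R$ and a set of \emph{good} words of length $Rn$, of probability at least $1-e^{-cn}$, with the following property. If $B,B'$ are the products of two independent random words of length $Rn$, then for all primes $p\le2n^A$
$$\bE\big[p^{4\dim\ker_{\bF_p}(B-B')}\,\one_{\text{both words are good}}\big]\le n^{\gamma n}.$$
\end{prop}

\subsection{Free letters}\label{sec:free}
Let $\eps\in(0,1/4)$ be the absolute constant of Lemma \ref{lem:weight}, and put
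$$m=\lfloor(\eps/8)\log n\rfloor,\qquad \ell=mn,\qquad H_0=\{1,\dots,\lfloor n^{1-\eps/8}\rfloor\}.$$
Let $H$ be the set of $i\in H_0$ such that, in the first $m$ slots, $i$ is never a source, and at least $m/2$ of these slots contain a letter with receiver $i$ and source outside $H_0$. A letter in the first $m$ slots is \emph{free} if its receiver is in $H$ and its source is outside $H_0$.

Let $\cF$ be the $\sigma$-algebra generated by the whole sequence $(E_t)$ with the sources and signs of the free letters erased. Changing these signs, and changing these sources within $[n]\setminus H_0$, affects neither $H$ nor the positions of the free letters. So, given $\cF$, the erased data are independent and uniform.

No index of $H$ is a source up to time $\ell$. Hence for $t\le\ell$ the rows of $w_t$ outside $H$ are $\cF$-measurable. For $i\in H$, row $i$ of $w_\ell$ is an $\cF$-measurable row plus
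\begin{equation}\label{eq:row}
\sum_t\sigma_t\cdot(\text{row }j_t\text{ of }w_{t-1}),
\end{equation}
the sum being over the free letters $E_t=I+\sigma_te_{ij_t}$ with receiver $i$.

For $k\ge k_0$ put $N=E_k\cdots E_{\ell+1}$ and $M=w_\ell N$, so that $w_k=NMN^{-1}$. We call $M$ \emph{controllable} over a field $K$ if the vectors $M^ae_i$ with $i\in H$, $0\le a<n$, span $K^n$. Equivalently, no eigenvector of $M^\top$ over $\overline K$ vanishes on $H$. Equivalently again, the rows of $M-\lambda$ outside $H$ are independent for every $\lambda\in\overline K$. (This is the Hautus criterion of control theory.) The last form shows that controllability is an event in $\cF$. The following is proved in Appendix \ref{app:control}.

\begin{prop}\label{prop:control}
With high probability, $M$ is controllable over $\bQ$ for all $k$ with $\max(\tau,k_0)\le k\le n^{20}$.
\end{prop}

\subsection{Counting eigenvectors}
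Fix $A\ge2$. Choose a constant $\eta>0$ with $(2\eta)^{m/4}\le(2n^A)^{-6}$. Let $\varphi_0(u)$ be the average of $\cos(2\pi u_j/p)$ over $j\notin H_0$.

\begin{defn}
A matrix $V\in\bF_p^{n\times r}$ is \emph{spread} if $|V(t)\xi|\ge\delta n$ for all $\xi\ne0$ and $0\le t\le\ell$. A slot is \emph{biased} for $V$ if $|\varphi_0(V(t-1)\xi)|>2\eta$ for some letter $E_t$ in it and some $\xi\neq0$. The matrix $V$ is \emph{flat} if fewer than $m/4$ of the first $m$ slots are biased.
\end{defn}

Flatness of a given $V$ is an event in $\cF$. Let $Z(\Lambda)$ be the number of spread $V$ with $w_kV=V\Lambda$.

\begin{prop}\label{prop:count}
There is an event $\cG$ of probability at least $1-e^{-cn}$ such that the following hold for $k\ge k_0$, primes $p\in[n^A,2n^A]$, $r\le4$, and upper triangular $\Lambda\in GL_r(\bF_p)$.
\begin{enumerate}
\item Given $\cF$, if $V$ is flat then the rows of $V(\ell)$ in $H$ are independent, and each takes any given value with probability at most $p^{-r}(1+p^{-2})$.
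\item The number of spread, non-flat $V$ with $w_kV=V\Lambda$, multiplied by $\one_\cG$, has expectation at most $e^{-n}$.
\item If $\cA\in\cF$ and $M$ is controllable over $\bF_p$ on $\cA$, then $\bE[Z(\Lambda)\one_{\cA\cap\cG}]\le\bP(\cA)+2/p$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) By \eqref{eq:row} the rows are independent, and the Fourier coefficient of row $i$ at $\xi\neq0$ has modulus $\prod_t|\varphi_0(V(t-1)\xi)|$. At least $m/4$ of these $t$ lie in slots that are not biased. So the modulus is at most $p^{-6}$, and Fourier inversion gives the claim.

(ii) Let $V$ be spread and not flat. As $|\varphi-\varphi_0|\le\eta$, there are $q=\lceil m/8\rceil$ times $t_1<\dots<t_q<\ell$, at least $n$ apart, and vectors $\xi_1,\dots,\xi_q$, such that $V(t_a)\in\Omega_a$ for all $a$. Here $\Omega_a$ is the set in Lemma \ref{lem:gap} for $\delta,\eta,\xi_a$. There are $e^{O(\log^2n)}$ choices of these data.

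Let $c_1$ be the constant of that lemma. Apply Proposition \ref{prop:HS} with $\gamma=c_1\eps/100$, and let $\cG$ be the event that the two blocks of $Rn$ letters following slot $m+1$ are good. Define $P_*(V,V')$ to be the probability that a random word of length $Rn$ is good and takes $V$ to $V'$. Its Hilbert--Schmidt norm satisfies
$$\|P_*\|_{HS}^2=\bE\big[\#\{V:BV=B'V\}\,\one_{\text{both words are good}}\big]\le n^{\gamma n}.$$
For fixed data, the expected number of solutions on $\cG$ with all $V(t_a)\in\Omega_a$ is the trace of
$$P^{t_1}\,\one_{\Omega_1}P^{t_2-t_1}\cdots\one_{\Omega_q}P^{\ell+n-t_q}\;P_*P_*\;P^{k-\ell-n-2Rn}\,J,$$
where $J$ is the permutation matrix with $J(V\Lambda,V)=1$. This trace is at most $e^{-c_1nq}\|P_*\|^2_{HS}$. Since $q\ge(\eps/72)\log n$, the claim follows.

(iii) Write $V=NV'$. The equation becomes $MV'=V'\Lambda$, and its rows outside $H$ form an $\cF$-measurable linear system. By controllability, solving column by column, this system has exactly $p^{r|H|}$ solutions. For each of them, the remaining equations prescribe the rows of $V(\ell)$ in $H$. By (i), the conditional expectation of the number of flat solutions is at most $(1+p^{-2})^n\le1+1/p$. Now add (ii).
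\end{proof}

\section{Proof of Theorem \ref{thm:main} for walks of polynomial length}\label{sec:poly}
The main part of Theorem \ref{thm:main} is the following.

\begin{thm}\label{thm:poly}
With high probability, $w_k$ is large for all $k$ with $\tau\le k\le n^{20}$.
\end{thm}

We derive it from two lemmas. In both, $k_0\le k\le n^{20}$.

\begin{lem}\label{lem:arith}
If $\cA\in\cF$ and $M$ is controllable over $\bQ$ on $\cA$, then
$$\bP(\cA\cap\{w_k\text{ is not large}\})\le4\,\bP(\cA\cap\cL_k)+O(n^{-30}).$$
\end{lem}

\begin{lem}\label{lem:events}
There are events $\cA_k\in\cF$ on which $M$ is controllable over $\bQ$, such that $\sum_k\bP(\cA_k\cap\cL_k)=o(1)$, and with high probability $\cA_k$ holds for all $k\geq\tau$ in the above range.
\end{lem}

To obtain Theorem \ref{thm:poly}, apply Lemma \ref{lem:arith} to $\cA_k$, sum over $k$, and recall that $\tau\ge k_0$ with high probability.

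\subsection{Prime ideals}
Fix a smooth function $g\geq0$, not identically zero, with compact support in $(1,2)$. For large $X$, let $\nu$ be the probability measure on the primes proportional to $g(p/X)\log p$. For a number field $K$ of degree $d$ and discriminant $D_K$, let $\pi_K(p)$ be the number of prime ideals of norm $p$.

\begin{lem}\label{lem:PIT}
Uniformly in $K$, we have $\sum_p\nu(p)\pi_K(p)=1+O\big((d+\log|D_K|)X^{-1/64}\big)$. Also $\nu(p)\ll X^{-1}\log X$.
\end{lem}
\begin{proof}
Let $s=63/64+it$ and $Q=\log|D_K|+d\log(|t|+2)$. By \cite[Lemmas 5.4 and 5.6]{LO}, there are $O(Q)$ non-trivial zeros $z$ of $\zeta_K$ with $|\operatorname{Im}z-t|\le1$, and $\zeta_K'/\zeta_K(s)$ is the sum of $(s-z)^{-1}$ over them, up to $O(Q)$. By Theorem \ref{thm:CT} it is $O(Q)$. Mellin inversion and a shift of the contour to this line give
$$\sum_{\mathfrak p,\;a\ge1}g(\mathrm N\mathfrak p^a/X)\log\mathrm N\mathfrak p=X\int g+O\big((d+\log|D_K|)X^{63/64}\big).$$
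The terms for which $\mathrm N\mathfrak p^a$ is not prime contribute $O(dX^{1/2}\log^2X)$. Divide by the same formula for $K=\bQ$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:arith}}
For each eigenvalue $\lambda$ of $w_k$ choose a basis of its eigenspace whose non-zero coordinates are, up to sign, minors of $w_k-\lambda$. Do this compatibly with the Galois action. Make a list of the non-zero numbers of the following kinds:
\begin{enumerate}
\item differences of eigenvalues;
\item minors of $w_tV$, where $t\le\ell$ and $V$ consists of at most four of the chosen eigenvectors;
\item one maximal minor of each of the matrices $(M^ae_i)_{a<n,\,i\in H}$ and $(M^ae_i)_{a<n}$, $i\in H$, that has rank $n$.
\end{enumerate}
The list has $n^{O(1)}$ members. As $\|w_t\|\le2^t$, each is an algebraic integer of degree at most $n^4$ whose conjugates are at most $\exp(n^{O(1)})$. Call a prime \emph{regular} if it is coprime to all of them. All but $n^{O(1)}$ primes are regular.

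Let $K$ be generated by at most four eigenvalues. It has a primitive element which is a combination of them with integer coefficients of size $n^{O(1)}$, so $\log|D_K|\le n^{O(1)}$. All these exponents are absolute. By Lemma \ref{lem:PIT} we may fix an absolute constant $A\ge40$ such that, with $X=n^A$,
\begin{equation}\label{eq:regular}
\sum_{p\text{ regular}}\nu(p)\pi_K(p)\ge1-n^{-31}.
\end{equation}
We use Proposition \ref{prop:count} with this $A$.

Let $(\lambda_1,\dots,\lambda_r)$ run over representatives of the Galois orbits of tuples of distinct eigenvalues. A prime ideal of $\bQ(\lambda_1,\dots,\lambda_r)$ of regular prime norm $p$ reduces the tuple to an element of $(\bF_p^\times)^r$. Different pairs (orbit, prime ideal) give different elements. Indeed, fix a prime of $\bQ(w_k)$ above $p$. The element is the reduction of a conjugate tuple modulo this prime, and distinct eigenvalues have distinct reductions.

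For $r=1$ and $r=4$ put
$$Z_r=\sum_{p\text{ regular}}\frac{\nu(p)}{(p-1)^r}\sum_{\Lambda\in GL_r(\bF_p)\text{ diagonal}}Z(\Lambda).$$
On $\cA$, the matrix $M$ is controllable modulo every regular prime. Apply Proposition \ref{prop:count}(iii), for each $p$, to the intersection of $\cA$ with the event of controllability over $\bF_p$. We get $\bE[Z_r\one_{\cA\cap\cG}]\le\bP(\cA)+2/X$. Consequently, if $\cT'\subset\cT\subset\cA\cap\cG$ are events with $Z_r\ge1-n^{-30}$ on $\cT$ and $Z_r\ge2-n^{-30}$ on $\cT'$, then
\begin{equation}\label{eq:compare}
\bP(\cT')\le\bP(\cA\setminus\cT)+O(n^{-30}).
\end{equation}

\subsubsection{One irreducible factor}
Let $\cT_1$ be the part of $\cA\cap\cG$ on which all eigenvectors of $w_k$ over $\overline\bQ$ have weight at least $\delta n$ at all times. By Proposition \ref{prop:support},
$$\bP(\cA\setminus\cT_1)\le\bP(\cA\cap\cL_k)+e^{-cn}.$$
On $\cT_1$, the chosen eigenvectors are spread modulo regular primes, and two of them stay independent. Each has $p-1$ non-zero multiples. By \eqref{eq:regular}, $Z_1\ge1-n^{-30}$ on $\cT_1$. Moreover $Z_1\ge2-n^{-30}$ if there are two non-conjugate eigenvalues, or an eigenspace of dimension at least two.

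Let $\cT_2$ be the part of $\cT_1$ on which $\chi_{w_k}=f^e$ with $f$ irreducible and all eigenspaces are lines. By \eqref{eq:compare},
$$\bP(\cA\setminus\cT_2)\le2\,\bP(\cA\cap\cL_k)+O(n^{-30}).$$

\subsubsection{Multiple roots}
Let $Y(p)$ count the pairs $(i,\lambda)\in H\times\bF_p^\times$ for which $e_i$ is a cyclic vector of $M$ over $\bF_p$, and $\lambda$ is a multiple root of $\chi_{w_k}$ having a spread eigenvector. On $\cT_2$ the $\bQ[M]$-module $\bQ^n\simeq\bQ[T]/(f^e)$ has a unique maximal submodule. So one of its generators $e_i$, $i\in H$, is cyclic. If $e\ge2$, then $\sum_p\nu(p)Y(p)\ge1/2$ by \eqref{eq:regular}. We will show that
\begin{equation}\label{eq:Y}
\bE[Y(p)\one_\cG]\ll n^6/p,
\end{equation}
which gives $\bP(\cT_2\cap\{e\ge2\})=O(n^{-30})$.

Fix $i\in H$. Let $\cF_i$ be generated by $\cF$ and the free letters whose receiver is not $i$. The column $u(T)=\operatorname{adj}(T-M)e_i\in\bF_p[T]^n$ does not involve row $i$ of $M$, so it is $\cF_i$-measurable. Expanding $(T-M)^{-1}$ in powers of $T^{-1}$ shows that $e_i$ is cyclic if and only if the entries of $u$ are linearly independent. Assume this. They are then a basis of the polynomials of degree less than $n$, so $u(\lambda)\neq0$ for all $\lambda$.

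For $t\le\ell$, the entries of $w_tNu(T)$ outside $H$ are independent $\cF_i$-measurable polynomials. Any two of them have a non-zero Wronskian, since $p>n$. Call $\lambda$ \emph{exceptional} if it is a root of one of these Wronskians. There are at most $n^5$ exceptional values, and they are determined by $\cF_i$.

Since $(T-M)u(T)=\chi_{w_k}(T)e_i$, the eigenspace of $w_k$ at a root $\lambda$ is spanned by $Nu(\lambda)$. If this vector is flat, then by Proposition \ref{prop:count}(i) it is an eigenvector for $\lambda$ with probability at most $2/p$, given $\cF_i$. Spread non-flat eigenvectors are covered by Proposition \ref{prop:count}(ii). So exceptional values contribute $O(n^6/p)$ to \eqref{eq:Y}.

If $\lambda$ is a multiple root and is not exceptional, then differentiation shows that $V=N\,(u(\lambda),u'(\lambda))$ solves $w_kV=V\Lambda$ for $\Lambda=\left(\begin{smallmatrix}\lambda&1\\0&\lambda\end{smallmatrix}\right)$. Any two rows of $V(t)$ outside $H$ are independent, so $V$ is spread. Multiplying $V$ by the centralizer of $\Lambda$ gives $Z(\Lambda)\ge p(p-1)$. Also $M$ is controllable over $\bF_p$. By Proposition \ref{prop:count}(iii), this happens on $\cG$ with probability $O(p^{-2})$ for each $\lambda$. Summing over $i$ and $\lambda$ completes the proof of \eqref{eq:Y}.

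\subsubsection{Transitivity}
Let $\cT_3$ be the part of $\cT_2$ on which $\chi_{w_k}$ is irreducible. On $\cT_3$, let $v\ne0$ be a combination over $\overline\bQ$ of four of the chosen eigenvectors. Each conjugate of $v$ involves at most four members of the eigenbasis, and by transitivity every member is involved in some conjugate. A greedy choice gives at least $n/4$ independent conjugates. Their images under $w_t$ all have the same support. Hence $|v(t)|\ge n/4$ for every $t$.

Thus, if $V$ consists of four of the chosen eigenvectors, any set of more than $3n/4$ rows of $V(t)$ has rank $4$. This persists modulo regular primes, so the reductions of $V$ are spread. Their columns can be scaled in $(p-1)^4$ ways. By \eqref{eq:regular}, $Z_4\ge1-n^{-30}$ on $\cT_3$, and $Z_4\ge2-n^{-30}$ unless the Galois group is $4$-transitive. By the classification of finite simple groups, a $4$-transitive group of degree above $24$ contains the alternating group \cite[Theorem 4.11]{Ca}. A second use of \eqref{eq:compare} proves the lemma.\qed

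\subsection{Proof of Lemma \ref{lem:events}}
Define $\tau^\circ\ge\tau$ like $\tau$, but ignoring the sources of the free letters. It is $\cF$-measurable. If $k_0\le\tau<\tau^\circ$, some index is the source of one of the first $\ell$ letters with receiver in $H_0$, but of none of the first $k_0$ letters with receiver outside $H_0$. This has probability at most
$$n\cdot\frac{\ell|H_0|}{n(n-1)}\Big(1-\frac{n-1-|H_0|}{n(n-1)}\Big)^{k_0-1}=n^{-\eps/8+o(1)}.$$
So $\tau^\circ=\tau$ with high probability. Put
$$\cA_k=\{k\ge\tau^\circ\}\cap\{\bP(\cL_k\mid\cF)<1/2\}\cap\{M\text{ is controllable over }\bQ\}.$$
The least $k\ge\max(\tau^\circ,k_0)$ with $\bP(\cL_k\mid\cF)\ge1/2$ is $\cF$-measurable. The probability that it exists is therefore at most twice the probability that $\cL_k$ holds for some $k\geq\max(\tau,k_0)$. By Corollary \ref{cor:loops} and Proposition \ref{prop:control}, with high probability $\cA_k$ holds for all $k\ge\tau$ in our range.

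Now form a second word by resampling the erased data independently, given $\cF$. On $\cA_k$ the second word has no loop with conditional probability at least $1/2$. So $\bP(\cA_k\cap\cL_k)$ is at most twice the expected number of active loops of the first word which are not loops of the second. A loop can be lost only if a free letter is active in one of the two words. Given the first word, this has probability at most
$$\sum_{t:\ \text{the receiver of }E_t\text{ is in }H_0}\big(\one_{E_t\text{ active}}+2|U_{t-1}|/n\big).$$
By invariance under permutations of $[n]$, the sum of this over all active loops has expectation at most $2(|H_0|/n)a(k)$. Proposition \ref{prop:loops} now gives $\sum_k\bP(\cA_k\cap\cL_k)\le n^{-\eps/8+o(1)}$.\qed

\section{From polynomial length to all lengths}\label{sec:long}
For $k>n^{20}$ the argument of \cite{Ri,K1} applies. We give it with the uniformity in $n$ that we need.

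By Kassabov \cite{Ka}, the Kazhdan constant of $SL_n(\bZ)$ for the elementary matrices is at least $(42\sqrt n+860)^{-1}$. So on every finite quotient the non-trivial eigenvalues of the walk are at most $1-cn^{-3}$. The relation $[I+e_{12},I+e_{23}]=I+e_{13}$ has odd length five, so they are at least $-1+cn^{-2}$. Let $q$ be the product of the primes in $(k^{1/4},2k^{1/4}]$. There are at least $k^{1/5}$ such primes, and $\log q\ll k^{1/4}$. The total variation distance of $w_k$ from the uniform law on $\prod_{p\mid q}SL_n(\bF_p)$ is at most $q^{n^2}e^{-ck/n^3}\le e^{-\sqrt k}$.

Fix a prime $d$ with $n/2<d\le n-3$. A separable monic polynomial of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of a proportion at least $(p-1)p^{-n}$ of $SL_n(\bF_p)$, since the centralizer in $GL_n(\bF_p)$ has at most $p^n$ elements. For $b\ge3$ and $p\mid q$, counting elements of $\bF_{p^b}$ of given norm shows that at least $p^{b-1}/(2b)$ monic irreducible polynomials of degree $b$ have a given non-zero constant term. So each of the factorization types $(n)$ and $(d,n-d)$ has proportion $\gg n^{-2}\geq k^{-1/10}$ in $SL_n(\bF_p)$.

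Outside an event of probability $O(\exp(-ck^{1/10}))$, both types occur for $w_k$ modulo primes dividing $q$. The Galois group is then transitive and contains a $d$-cycle. It is primitive because $d>n/2$, and it contains $A_n$ by Jordan's theorem. The probabilities sum to $o(1)$ over $k>n^{20}$. With Theorem \ref{thm:poly}, this proves Theorem \ref{thm:main}.\qed

\section{Applications and limitations}\label{sec:apps}
\subsection{The critical window}
We prove Corollary \ref{cor:window}. The assertions on $\tau_1$ and $\tau_2$ follow from Theorem \ref{thm:main} and Lemma \ref{lem:coupon}. Let $U,U'$ be as in that lemma; we may assume that they are disjoint. The subspace of vectors vanishing on $U$, and its subspace spanned by $e_j$, $j\in U'$, are invariant under all $k$ letters. Hence $\chi_{w_k}=(T-1)^{|U|+|U'|}g$, where $g$ comes from the word on $[n]\setminus(U\cup U')$ formed by the letters with both indices there.

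Fix disjoint sets $S,S'$ of bounded size and condition on $S\subset U$, $S'\subset U'$. This event has probability $O(n^{-|S|-|S'|})$, and the letters remain independent. Those avoiding $S\cup S'$ form a random word on the other indices. With high probability there are at most $\log^2n$ further letters, and their indices outside $S\cup S'$ are uniform. If the shorter word misses an index as a receiver or as a source, then with high probability so does the full word, and $(U,U')\ne(S,S')$. Otherwise Theorem \ref{thm:main} applies to the shorter word. So the probability that $(U,U')=(S,S')$ and $g$ fails the conclusion is $o(n^{-|S|-|S'|})$. Sum over $S,S'$ and use Lemma \ref{lem:coupon}.\qed

\subsection{Automorphisms of free groups}
We prove Corollary \ref{cor:free}. For $k<\tau$, either $\Phi_k$ fixes some $x_j$, or it preserves some free factor $\langle x_j:j\ne i\rangle$.

Suppose that $w_k$ is large, and let $a\ge1$. The Galois group is primitive, so the $a$-th powers of the eigenvalues are all distinct or all equal. In the second case they equal $\pm1$ and the Galois group is abelian, which is false. So $w_k^a$ is large. It preserves no non-zero proper rational subspace, and thus $\Phi_k$ is fully irreducible.

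A fully irreducible automorphism with a non-trivial periodic conjugacy class is induced by a homeomorphism of a compact surface with one boundary component \cite[Theorem 4.1]{BH}. If the surface is non-orientable, its boundary gives an eigenvalue $\pm1$ of $w_k$. If it is orientable, $w_k^2$ is symplectic, and the pairs of inverse eigenvalues contradict primitivity. So $\Phi_k$ has no such class, and its mapping torus is hyperbolic by \cite{Br}.\qed

\subsection{Other fields, and the discriminant}\label{sec:remarks}
As in \cite{LR}, one may replace $\bQ$ by a fixed finitely generated field $F$ of characteristic zero. The group $\Gal(F(w_k)/F)$ has index at most $[F\cap\overline\bQ:\bQ]$ in $\Gal(\bQ(w_k)/\bQ)$, and $A_n$ has no proper subgroup of index less than $n$. So Theorem \ref{thm:main} holds over $F$.

We expect the Galois group at time $\tau$ to be $S_n$ with high probability, but we have not proved this. Counting orbits on tuples of bounded length cannot distinguish $S_n$ from $A_n$. One must show that the discriminant is not a square; see \cite{BBK} for this problem in the case of independent coefficients.

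\appendix
\section{Coranks of short products}\label{app:rank}
Here we prove Proposition \ref{prop:HS}. The following observation is used in both appendices.

\begin{lem}\label{lem:random}
Fix a word of length at most $n^2$ and a subspace $W\le\bF_2^n$ of dimension $d\ge\sqrt n$. With high probability a uniform $v\in W$ satisfies $|v(t)|\ge d/4$ for all $t$.
\end{lem}
\begin{proof}
At each time, some $d$ coordinates of $v(t)$ are independent fair bits. Apply Hoeffding's inequality.
\end{proof}

\begin{prop}\label{prop:corank}
For $\beta\in(0,1)$ and $\kappa>0$ there are an integer $R$ and a set of good words of length $Rn$, of probability at least $1-e^{-cn}$, such that for every $n\times n$ matrix $D$ over $\bF_2$, the product $B$ of a random word satisfies
$$\bP\big(\text{the word is good and }\dim\ker_{\bF_2}(B-D)\ge\beta n\big)\le n^{-\kappa n}.$$
\end{prop}

This implies Proposition \ref{prop:HS}. A letter at most doubles the largest minor of a matrix, so the minors of $B$ and $B'$ are at most $2^{Rn}$. By Laplace expansion those of $B-B'$ are at most $4^{(R+1)n}$. A non-zero minor of maximal size is divisible by $p^a$, where $a$ is the drop in rank modulo $p$. Therefore
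$$p^{\dim\ker_{\bF_p}(B-B')}\le e^{O(n)}p^{\dim\ker_{\bQ}(B-B')}\le e^{O(n)}p^{\dim\ker_{\bF_2}(B-B')}.$$
With $\kappa=4A$, the expectation in Proposition \ref{prop:HS} is at most $e^{O(n)}n^{4A\beta n}$. Take $\beta\le\gamma/(5A)$.

\subsection{Good words}
We work over $\bF_2$. Put $L_0=\lceil16(\kappa+1)/\beta\rceil$, let $L$ be a much larger constant, and put $R=\lceil128\,L!/\beta\rceil$. A \emph{run} is a pair $(i,\rho)$ such that, in slot $\rho$, the index $i$ is the source of no letter and the receiver of exactly $L$ letters. These are the letters of the run. The $i$-th coordinate of a dual trajectory is constant during this slot; we call it the value at the run.

A trajectory or dual trajectory is \emph{heavy} if its weight is always at least $\beta n/8$. A run is \emph{poor} for a trajectory $v$ if fewer than $L_0$ of its letters $E_t$ have their source in the support of $v(t-1)$. A word is \emph{good} if
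\begin{enumerate}
\item no heavy dual trajectory vanishes at all the runs, and
\item each heavy trajectory has fewer than $\beta n/4$ poor runs.
\end{enumerate}

A slot contains $(1+o(1))e^{-2}n/L!$ runs on average. By McDiarmid's inequality, outside an event of probability $e^{-cn}$ every slot contains at least $n/(8\,L!)$. Given the earlier slots and the number of runs in a slot, their indices form a uniform subset of $[n]$. So a fixed initial vector violates (i), with this many runs present, with probability at most $(1-\beta/8)^{Rn/(8\,L!)}\le e^{-2n}$. There are $2^n$ initial vectors.

For (ii), choose the initial vector, $q=\lceil\beta n/4\rceil$ pairs $(i,\rho)$, the positions of their letters, and $L-L_0$ letters of each whose source is outside the current support. Revealing the word in order, we bound the probability of failure by
$$2^n\binom{Rn}{q}\Big[\binom nLn^{-L}L^{L_0}(1-\beta/9)^{L-L_0}\Big]^q
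\le2^n\Big[\frac{4eR}{\beta\,L!}\,L^{L_0}(1-\beta/9)^{L-L_0}\Big]^q.$$
As $R/L!\le129/\beta$, this is at most $e^{-n}$ for large $L$. Thus good words have probability at least $1-e^{-cn}$.

\subsection{Proof of Proposition \ref{prop:corank}}
There are at most $2^{Rn}$ possible sets of runs. Fix one, with $s$ members. Condition on its members being runs, on all the receivers, and on all the letters outside these runs. The sources of the remaining letters are independent. Each is uniform on the indices that do not belong to our runs in its slot, and there are at least $n/2$ of these. We bound the probability that the word is good, has exactly these runs, and has $\dim\ker(B-D)\geq\beta n$.

To $(v,z)\in\bF_2^n\times\bF_2^s$ attach a sequence of vectors as follows. Start from $v$, apply the letters outside the runs, and skip the others. At the end of slot $\rho$, add $z_x$ to coordinate $i$ for each run $x=(i,\rho)$. The coordinates are linear forms in $(v,z)$, determined by the conditioning. Cut the time line of each coordinate whenever something is added to it. This gives at most $(R+1)n$ \emph{segments}, each carrying one linear form.

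The source of a letter of a run selects a segment. The \emph{equation of the run} $x$ says that $z_x$ is the sum of the $L$ selected forms. Let $W_0$ be the space of $(v,z)$ whose sequence ends at $Dv$. The solutions in $W_0$ of all $s$ equations correspond bijectively to the vectors $v\in\ker(B-D)$.

Consider the map sending $z$ to the endpoint of the sequence of $(0,z)$. A vector annihilating its image is the endpoint of a dual trajectory of the shortened word which vanishes at all the runs. The skipped letters act trivially on such a trajectory, so it is also a dual trajectory of the full word. If the word is good, (i) and Lemma \ref{lem:random} show that the annihilator has dimension less than $\beta n/2$. Hence $\dim W_0\le s+\beta n/2$. If moreover $\dim\ker(B-D)\ge\beta n$, then at least $\beta n/2$ of the equations are redundant when they are imposed one at a time.

We reveal the runs one at a time, keeping the current solution space $W$ and a subspace $W'\le W$. Initially both equal $W_0$. Put $b=\lceil\sqrt n\,\rceil$. Before revealing a run, repeat the following as long as possible: if a set $S$ of segments, each non-zero on $W'$, has rank less than $|S|/b$ on $W'$, replace $W'$ by the common kernel of $S$ in $W'$. Then reveal the run and impose its equation on both $W$ and $W'$. Each segment is used in at most one set $S$, so $W'$ always has codimension $O(\sqrt n)$ in $W$.

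Call a run \emph{costly} if, when it is revealed, its equation holds identically on $W'$ and at least $L_0$ of its letters select segments that are non-zero on $W'$. We claim that this has conditional probability $O(n^{-L_0/4})$. The Rado--Horn theorem \cite{Ho} says that a finite family of vectors splits into $b$ independent families if each subfamily $S$ has rank at least $|S|/b$. This applies to the segments that are non-zero on $W'$. For a letter $E_t$ of the run, with random selected form $f_t$, put
$$F_t(u)=\bE\big[(-1)^{f_t(u)}\one_{f_t|_{W'}\ne0}\big],\qquad u\in W'.$$
For uniform $u$, independent forms give independent signs. By Khintchine's inequality and Cauchy--Schwarz, $\|F_t\|_{L_0}\le(2/n)\sqrt{L_0bn}=O(n^{-1/4})$. Choose $L_0$ letters of the run and condition on the others. The probability that their forms are non-zero on $W'$ and have a prescribed sum $f$ there is
$$\bE_u\Big[(-1)^{f(u)}\prod_tF_t(u)\Big]\le\prod_t\|F_t\|_{L_0}=O(n^{-L_0/4}),$$
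by H\"older's inequality. This proves the claim.

On the event to be bounded, the final $W'$ has dimension at least $\beta n/2$. By Lemma \ref{lem:random} it contains an element whose trajectory is heavy. This element lies in every earlier $W'$. By (ii), at least $\beta n/4$ of the runs with redundant equations are not poor for it, and all these are costly. The total probability is therefore at most
$$2^{Rn}\cdot2^{Rn}\cdot\big(O(n^{-L_0/4})\big)^{\beta n/4}\le n^{-\kappa n}.\qed$$

\section{Multiplicities and controllability}\label{app:control}
Here we prove Proposition \ref{prop:control}. We begin with two lemmas over $\bF_2$. The weight of a trajectory over $\bF_2$ is a birth and death chain, studied for instance in \cite{BP}. From $x$ it rises with probability $x(n-x)/(n(n-1))$ and falls with probability $x(x-1)/(n(n-1))$.

\begin{lem}\label{lem:weight}
There is an absolute $\eps\in(0,1/4)$ such that a random word of length between $\frac13n\log n$ and $n\log n$ has the following property with probability at least $1-e^{-\sqrt n}$. If $v\in\bF_2^n$ satisfies $|v(t)|\ge n^{1-\eps}$ for all $t$, then the average of $|v(t)|$ over $t$ is at least $0.4n$.
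\end{lem}
\begin{proof}
Call $t$ intermediate if $0.01n\le|v(t)|\le0.45n$. Apply Lemma \ref{lem:gap} with $p=2$, $\alpha=0.01$ and $\eta=0.1$. The expected number of $v$ having $q+1$ intermediate times at least $n$ apart is at most $n^{2q+2}2^ne^{-cnq}$. This is at most $e^{-n}$ for an absolute constant $q$. So we may assume that the intermediate times of every trajectory are covered by $q$ intervals of length $n$. On each of the at most $q+1$ remaining intervals, the weight stays above $0.45n$ or below $0.01n$.

Let $n^{1-\eps}\le y\le x\le0.01n$, and let $x'$ be the weight one step after $x$. Since $(1+1/x)^{-y}\le1-y/(2x)$ and $(1-1/x)^{-y}\le1+3y/x$, we have $\bE(x'/x)^{-y}\le1-y/(3n)$. So a trajectory starting at weight $y$ stays in $[y,0.01n]$ for $h=\lceil9\eps n\log n\rceil$ steps with probability at most $(n/y)^ye^{-yh/(3n)}$. Summed over the $\binom ny$ initial vectors, this is at most $(en^{-\eps})^y$.

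Now sum over $y$, the initial time and the two directions of time. Applying the result at a time of least weight, we may assume that no trajectory stays in $[n^{1-\eps},0.01n]$ for $2h$ steps. The proportion of times with $|v(t)|\le0.45n$ is then at most $54(q+1)\eps+o(1)$, which is below $0.1$ for small $\eps$.
\end{proof}

The next proof treats a corank as a random walk with a drift, an idea used in \cite{CTV}.

\begin{lem}\label{lem:mult}
Let $D_1,D_2$ be $n\times n$ matrices over $\bF_2$, and let $B$ be the product of a random word of length $\lfloor\frac12n\log n\rfloor$. With probability at least $1-\exp(-n^{1/3})$, every non-zero eigenvalue of $D_1BD_2$ in $\overline\bF_2$ has geometric multiplicity less than $8n^{1-\eps}$.
\end{lem}
\begin{proof}
Build the word from a shorter random word by $10n$ insertions of a uniform letter at a uniform position. Each intermediate word is a random word. Outside an event of probability $O(ne^{-\sqrt n})$, all these words and their duals have the property in Lemma \ref{lem:weight}.

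Fix $\lambda\neq0$, and let $d$ be the current corank of $D_1BD_2-\lambda$. Suppose that $d\ge d_*:=4n^{1-\eps}$, and that the current word and its dual have the property. The map $D_2$ is injective on the kernel. The Galois conjugates of its image span a space defined over $\bF_2$, of dimension at least $d$, with the same supports at all times. The average weight in a subspace over $\bF_2$ is half the size of its support. By Lemmas \ref{lem:random} and \ref{lem:weight}, these supports have average size at least $(0.8-o(1))n$. The same holds for the dual trajectories coming from the left kernel.

Inserting $I+e_{ij}$ at the position $B=B_2B_1$ adds the matrix $(D_1B_2e_i)(e_j^\top B_1D_2)$. Consider two conditions: $e_j^\top B_1D_2$ is non-zero on the kernel, and $D_1B_2e_i$ pairs non-trivially with the left kernel. Each has probability at least $0.8-o(1)$. The corank changes by at most one. It falls if both conditions hold, and can rise only if both fail. So its expected change is at most $-1/2$.

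Suppose the final corank is at least $2d_*$, and let $q$ be the number of consecutive final steps starting from a corank of at least $d_*$. Either $q=10n$ and these steps change the corank by at least $-n$, or $q\ge d_*-1$ and they do not decrease it in total. By Azuma's inequality, summed over $q$, this has probability at most $e^{-cd_*}$. An eigenvalue of multiplicity at least $2d_*$ has degree at most $n^\eps$ over $\bF_2$. There are at most $2^{n^\eps+1}$ such elements, and we sum over them.
\end{proof}

\subsection{Proof of Proposition \ref{prop:control}}
Fix $k\in[k_0,n^{20}]$. For $\ell\le t\le k$ put $g_{t,j}=w_\ell E_k\cdots E_{t+1}e_j$. If $y$ is an eigenvector of $M^\top$, then $(y^\top g_{t,j})_j$ is proportional to the value at time $t$ of the dual trajectory of the eigenvector $w_\ell^\top y$ of $w_k^\top$. Apply Corollary \ref{cor:loops} and Proposition \ref{prop:support} to the dual word. With high probability, for all $k\geq\tau$ in our range,
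\begin{equation}\label{eq:star}
\#\{j:y^\top g_{t,j}\ne0\}\ge\delta n\quad\text{for all $t$ and all eigenvectors $y\in\overline\bQ^{\,n}$ of }M^\top.
\end{equation}
It suffices to show that, for each $k$, the probability that \eqref{eq:star} holds and $M$ is not controllable is at most $\exp(-n^{1/4})$.

Let $H'$ be the set of $i\in H$ which, in slot $m+1$, receive no letter and are the source of exactly one letter, that letter having its receiver outside $H_0$. Call it the \emph{exit letter} of $i$. An index of $H_0$ is not a source in the first $m$ slots with probability $\gg n^{-\eps/8}$. Given this, it lies in $H$ with probability $1-o(1)$, because $1-e^{-1}>1/2$. The condition in slot $m+1$ has probability $\gg1$. So $\bE|H'|\gg n^{1-\eps/4}$. By McDiarmid's inequality, $|H'|\ge n^{1-\eps/2}$ outside an event of probability $e^{-\sqrt n}$.

Let $\cF'$ be generated by the word with the receivers and signs of the exit letters erased. Given $\cF'$, these are independent and uniform in $([n]\setminus H_0)\times\{\pm1\}$. The indices of $H'$ receive nothing in slot $m+1$, so $g_{t,j}$ is $\cF'$-measurable for $j\notin H'$. In particular this holds for the columns $Me_j=g_{\ell,j}$. If $i\in H'$ has exit letter $E_t=I+\sigma e_{ji}$, then
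\begin{equation}\label{eq:exit}
Me_i=g_{\ell+n,i}+\sigma g_{t,j},
\end{equation}
and $g_{\ell+n,i}$ is $\cF'$-measurable too.

Let $M_0$ be $M$ with the rows and columns in $H'$ replaced by zeros. It is $\cF'$-measurable. Apply Lemma \ref{lem:mult} to the block of letters following slot $m+1$, conditioning on all other letters, and reduce modulo a prime above $2$. Outside an event of probability $\exp(-n^{1/3})$, every eigenvalue of $M_0$ which is an algebraic unit has geometric multiplicity less than $8n^{1-\eps}$.

If $M$ is not controllable, some eigenvector $y$ of $M^\top$ vanishes on $H'$. Its eigenvalue $\lambda$ is a unit. Then $y^\top M_0=\lambda y^\top$, and $y^\top Me_i=0$ for all $i\in H'$. Condition on $\cF'$ and fix one of the at most $n$ possible $\lambda$. Starting from the left eigenspace of $M_0$, reveal the exit letters one at a time and impose the equations $y^\top Me_i=0$.

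If an eigenvector satisfying \eqref{eq:star} survives, then before each step the current space contains a vector $y$ with $y^\top g_{t,j}\neq0$ for at least $\delta n/2$ indices $j\notin H_0$, where $t$ is the time of the next exit letter. Whenever the current space has this property, \eqref{eq:exit} shows that its dimension falls with conditional probability at least $\delta/4$, since for each such $j$ at most one sign satisfies the equation. There are at least $n^{1-\eps/2}$ steps and fewer than $8n^{1-\eps}$ falls. By Azuma's inequality this has probability at most $\exp(-cn^{1-\eps/2})$. Summing over $\lambda$ finishes the proof.\qed

\end{document}
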